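\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,amsthm}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\supp}{\operatorname{supp}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\EE}{\mathbb E}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\Ex}{\mathbf E}
\newcommand{\vep}{\varepsilon}

\title[Physical measures without absolute continuity]
{Physical measures without absolute continuity\\ for one-dimensional center direction}
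\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider partially hyperbolic $C^\infty$ diffeomorphisms with circle center leaves and one-dimensional stable bundle. We prove that every accessible one has finitely many physical measures, and that their basins contain Lebesgue almost every point. For these maps, this removes the absolute continuity of the center stable foliation from a theorem of Viana and Yang. No genericity, pinching or bunching condition takes its place. In particular, every $C^\infty$ partially hyperbolic diffeomorphism of a $3$-dimensional nilmanifold other than the torus has a unique physical measure, with basin of full volume.

The main step is a uniqueness theorem for Gibbs $u$-states with zero center exponent, which we prove by coupling.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

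Let $f$ be a diffeomorphism of a closed connected Riemannian manifold $N$. The \emph{basin} $B(\mu)$ of an invariant probability $\mu$ is the set of points $z$ whose empirical measures
$$
\frac1n\sum_{j=0}^{n-1}\delta_{f^j(z)}
$$
converge weakly to $\mu$. One calls $\mu$ \emph{physical} when $B(\mu)$ has positive volume. For partially hyperbolic maps, existence and finiteness of physical measures go back to Bonatti, Viana~\cite{BV} when the center direction is mostly contracting, and to Alves, Bonatti, Viana~\cite{ABV} when it is mostly expanding.

Viana, Yang~\cite{VY} treated diffeomorphisms with circle center leaves, with no assumption on the center Lyapunov exponents. They need two hypotheses: accessibility, and absolute continuity of the center stable foliation. The first holds on an open and dense set. The second often fails: as they show, it is incompatible with preserving a volume whose center exponent is positive. In this paper we prove that the second hypothesis is unnecessary for smooth maps with one-dimensional stable bundle.

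To illustrate, let $N=M\times S^1$ and let
$$
f_0(x,\theta)=(g_0(x),h_0(x,\theta))
$$
be a partially hyperbolic skew-product with vertical center bundle. Assume that the Anosov diffeomorphism $g_0$ has one-dimensional stable bundle. This is automatic if $\dim N=3$.

\begin{main}\label{t.A}
There is a $C^1$ neighborhood of $f_0$ in which every accessible $C^\infty$ diffeomorphism has finitely many physical measures. They are ergodic, and Lebesgue almost every point of $N$ is in the basin of one of them.
\end{main}

Accessibility cannot be omitted, since $g_0\times\id$ has no physical measure. In contrast with \cite{VY}, the center exponents may now be positive, as in the examples of Shub, Wilkinson~\cite{SW}. On some manifolds we obtain a statement with no hypothesis beyond partial hyperbolicity.

\begin{main}\label{t.B}
Every $C^\infty$ partially hyperbolic diffeomorphism of a $3$-dimensional nilmanifold other than $\TT^3$ has a unique physical measure, and its basin has full volume.
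\end{main}

Both theorems are special cases of Theorem~\ref{t.C} in the next section. We point out that the theorem of \cite{VY} allows stable bundles of any dimension and any regularity $C^k$, $k>1$. We do not know whether absolute continuity can be removed in that generality.

\section{Statement of results}

\subsection{Basic concepts}

A diffeomorphism $f$ is \emph{partially hyperbolic} if it has a dominated splitting $TN=E^u\oplus E^c\oplus E^s$ into non-trivial bundles, with $E^u$ uniformly expanded and $E^s$ uniformly contracted. We write $\cW^u$ and $\cW^s$ for the strong foliations. The map is \emph{accessible} if the only non-empty set saturated by both of them is $N$. It is \emph{dynamically coherent} if there are invariant foliations $\cW^{cu}$ and $\cW^{cs}$ tangent to $E^{cu}=E^c\oplus E^u$ and $E^{cs}=E^c\oplus E^s$. They intersect along a center foliation $\cW^c$. As in \cite{VY}, we denote by $\cP_1^\infty(N)$ the set of partially hyperbolic, dynamically coherent $C^\infty$ diffeomorphisms whose center leaves are circles and form a fiber bundle.

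Let $\psi=\log\|Df\mid E^c\|$ and $\psi_n=\sum_{j<n}\psi\circ f^j$. The \emph{center exponent} of an invariant probability is $\lambda^c(\mu)=\int\psi\,d\mu$. A \emph{Gibbs $u$-state} is an invariant probability whose conditional measures on strong unstable leaves are absolutely continuous. By a \emph{minimal set} we mean a non-empty, compact, $f$-invariant, $\cW^u$-saturated set with no proper subset of the same kind.

\subsection{The leaf space}

Let $f\in\cP_1^\infty(N)$ and $\dim E^s=1$. By Bohnet~\cite{Boh} (see also Gogolev~\cite{Gog}), applied to $f^{-1}$, the space of center leaves is a torus and the induced map is conjugate to a hyperbolic automorphism $A$. So there is a continuous bundle projection
$$
\pi:N\to\TT^d,\qquad \pi\circ f=A\circ\pi,
$$
whose fibers are the center leaves. Let $\RR^d=\EE^u\oplus\EE^s$ be the hyperbolic splitting of $A$, and let $e^{-\chi}$ be the contraction rate on the line $\EE^s$.

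Each strong leaf is mapped by $\pi$ homeomorphically onto a leaf of the corresponding linear foliation. Thus translations lift along strong leaves to continuous actions $(h^u_w)_{w\in\EE^u}$ and $(h^s_v)_{v\in\EE^s}$ on $N$, the \emph{holonomies}. They satisfy $fh^u_w=h^u_{Aw}f$ and $fh^s_v=h^s_{Av}f$.

\subsection{Physical measures}

Our main result is the following.

\begin{main}\label{t.C}
Let $f\in\cP_1^\infty(N)$ be accessible, with $\dim E^s=1$. Then $f$ has finitely many minimal sets. Each minimal set $K$ is the support of exactly one physical measure $\mu_K$, this measure is ergodic, and the union of the basins $B(\mu_K)$ has full volume in $N$. Moreover, for each $K$, either
\begin{itemize}
\item[(a)] $\lambda^c(\mu_K)\le0$, and $\mu_K$ is the only Gibbs $u$-state supported in $K$; or
\item[(b)] all Gibbs $u$-states supported in $K$ have positive center exponent, and $K$ contains a center unstable disk.
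\end{itemize}
\end{main}

Theorem~\ref{t.A} follows because, by \cite{HPS}, every $C^\infty$ diffeomorphism $C^1$ close to $f_0$ is in $\cP_1^\infty(N)$. Theorem~\ref{t.B} follows from Hammerlindl, Potrie~\cite[Propositions~1.9 and~6.4]{HP}; see also \cite[Section~2.1]{UVY}. Their work shows that on those nilmanifolds every partially hyperbolic diffeomorphism is dynamically coherent and accessible, its center leaves form a circle bundle, and it has a unique minimal set.

The difficulty lies in Gibbs $u$-states with zero exponent. Indeed, Hua, Yang, Yang~\cite{HYY} proved, for one-dimensional center, that almost every point is in the basin of a physical measure if there is at most one ergodic state of this kind. See also Crovisier, Yang, Zhang~\cite{CYZ} and, for several center bundles, Cao, Mi~\cite{CM}. In \cite{VY}, and in its extension to non-compact center leaves by Crovisier, Poletti~\cite{CP}, zero exponents are handled by an invariance principle~\cite{AV}. Absolute continuity provides the product structure which that argument needs.

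Another approach is based on transversality. It was introduced by Tsujii~\cite{Tsu} for generic surface endomorphisms, and adapted by Bortolotti~\cite{Bor} to some attractors with Lipschitz stable foliation and nearly neutral center. Recently, Tsujii, Zhang~\cite{TZ2} proved uniqueness of the physical measure, and exponential convergence to it, for all smooth perturbations of the time one map of a generic volume preserving $3$-dimensional Anosov flow. The rigidity theorems of Katz~\cite{Katz} and Eskin, Potrie, Zhang~\cite{EPZ} concern states with positive center exponent.

\subsection{Zero exponents}

The core of the paper is the next theorem.

\begin{main}\label{t.D}
Let $f$ be as in Theorem~\ref{t.C} and let $K$ be a minimal set. Suppose that all Gibbs $u$-states supported in $K$ have $\lambda^c\ge0$, and that an ergodic one, $\mu_0$, has $\lambda^c(\mu_0)=0$. Then $\mu_0$ is the only ergodic Gibbs $u$-state whose support contains $K$.
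\end{main}

Here is the idea. Take two unstable plaques at center distance $\delta$, and couple their iterates by giving them the same itinerary, in the manner of Young~\cite{You} and Dolgopyat~\cite{Dol}. Without absolute continuity, the coupling leaks mass at a rate $\delta^\alpha$, and a zero exponent provides no contraction to make up for it. We produce contraction by occasionally \emph{exchanging} two itineraries, much as in the reflection coupling of diffusions~\cite{LR}. We show that a favorable exchange is available with probability $\delta^\vep$, for any $\vep>0$, which outweighs the leak.

Section~\ref{s.gibbs} sets up a Markov chain on unstable plaques. Section~\ref{s.minimal} derives the geometric consequences of accessibility. Section~\ref{s.regularity} proves the regularity estimate behind the bound $\delta^\vep$; smoothness and $\dim E^s=1$ are essential there. Theorem~\ref{t.D} is proved in Section~\ref{s.zero} and Theorem~\ref{t.C} in Section~\ref{s.construction}.

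\section{Gibbs $u$-states}\label{s.gibbs}

From now on $f$ is as in Theorem~\ref{t.C}. Passing to a connected double cover or to $f^2$, we assume that $E^c$ is oriented and that $f$ preserves the orientation. The lift is still accessible: it has at most two accessibility classes, they are $\sigma$-compact and permuted transitively by the deck group, so they have non-empty interior and hence are open. Minimal sets and Gibbs $u$-states of the original map are obtained from those of the new one by projecting and taking finite unions or averages. So Theorems~\ref{t.C} and~\ref{t.D} descend.

We use the following facts from \cite[Section~11.2]{BDV}.

\begin{proposition}\label{p.gibbs}
The Gibbs $u$-states supported in a minimal set form a non-empty compact convex set. Ergodic components of Gibbs $u$-states are Gibbs $u$-states, and supports of Gibbs $u$-states are $\cW^u$-saturated. If $\mu$ is an ergodic Gibbs $u$-state then $B(\mu)$ has full volume in $\mu$-almost every strong unstable leaf. For Lebesgue almost every point, all accumulation points of the empirical measures are Gibbs $u$-states.
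\end{proposition}

\subsection{Holonomies and offsets}

Fix a smooth metric with $\|Df^{-1}\mid E^u\|<1$, scaled so that balls of radius $2$ in the strong leaves are nearly Euclidean. Let $B^u(x,r)$ be the closed ball in $\cW^u(x)$. The letters $C$, $c$, $\alpha$ denote positive constants that may change from line to line, with $\alpha\le1$, and $\asymp$ means equality up to a bounded factor. We recall some standard properties; see \cite{HPS,PSW,BW}.

\begin{itemize}
\item[(H1)] The invariant bundles and $\pi$ are H\"older, and so are $(w,x)\mapsto h^u_wx$ and $(v,x)\mapsto h^s_vx$ for bounded $w$, $v$. Strong leaves are $C^\infty$, and their jets of any given order are H\"older functions of the point.
\item[(H2)] Holonomies restrict to orientation preserving $C^1$ diffeomorphisms between center leaves, with derivative continuous in all variables. For bounded $v$, the derivative of $h^s_v$ at $x$ is $\exp\sum_{n\ge0}\big(\psi(f^nx)-\psi(f^nh^s_vx)\big)=1+O(|v|^\alpha)$.
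\item[(H3)] For a center arc $I$ and $z\in I$, we have $\log(|f(I)|/|I|)=\psi(z)+O(|I|^\alpha)$.
\end{itemize}
We also use \emph{bounded distortion}: the sums of a H\"older function along the backward orbits of two points at bounded distance in a strong unstable leaf differ by a bounded amount.

If $x'\in\cW^{cs}(x)$, there is a unique $v=v(x,x')\in\EE^s$ with $\pi x'=\pi x+v$. We call $h^s_{-v}x'\in\cW^c(x)$ the \emph{projection} of $x'$. The \emph{offset} $\Delta(x,x')$ is the signed length of a shortest center arc from $x$ to this projection. The \emph{companion} of $y=h^u_wx$ in $\cW^u(x')$ is $y'=h^u_wx'$. Note that $v(y,y')=v(x,x')$, and that $f$ respects projections and companions.

\subsection{A Markov chain on plaques}

Fix a Markov partition for $A$ into small rectangles $\mathsf R_i=o_i+U_i+V_i$. Here $U_i\subset\EE^u$ and $V_i\subset\EE^s$ are the closures of their interiors, and $0$ is interior to $U_i$. A \emph{plaque} over $\mathsf R_i$ is a set
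$$
P=\{h^u_wx_P:w\in U_i\}\quad\text{with}\quad \pi(x_P)\in o_i+V_i,
$$
labeled by $i$. We call $\pi(x_P)-o_i$ its \emph{stable coordinate}. Plaques form a compact space $\cX$, with $d(P,Q)=d(x_P,x_Q)$ for plaques over the same rectangle. In that case we write $v(P,Q)=v(x_P,x_Q)$, and the companions of the points of $P$ form $Q$.

The image $f^n(P)$ is a union of plaques $P_a$, the \emph{descendants} of $P$. They are indexed by the words $a$ of length $|a|=n$ that can follow the label of $P$. We write $a|k$ for the prefix of length $k$. Let $m_P$ be the probability on $P$ whose density with respect to leaf volume is proportional to
$$
z\mapsto\prod_{k\ge1}\frac{|\det Df\mid E^u|(f^{-k}x_P)}{|\det Df\mid E^u|(f^{-k}z)},
$$
and let $p_a(P)=m_P(f^{-n}P_a)$.

\begin{lemma}\label{l.chain}
\begin{enumerate}
\item The $\rho$-neighborhood of $\partial P$ has $m_P$-measure $O(\rho^\alpha)$.
\item $f^n_*m_P=\sum_{|a|=n}p_a(P)\,m_{P_a}$. Moreover $p_a(P)\asymp|\det Df^n\mid E^u|^{-1}$ on $f^{-n}P_a$, so that $p_a(P)\le Ce^{-cn}$.
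\item $m_P$ depends continuously on $P$, and $\log p_j(P)$ is H\"older for each letter $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
For some $n_0$, every plaque has a descendant of generation $n_0$ whose preimage is at a definite distance from its boundary. A point $\rho$-close to $\partial P$ must avoid these descendants $c\log(1/\rho)$ times in a row. By bounded distortion each such step removes a definite proportion of the volume, which gives (1). Hence descendants overlap in null sets, and (2) follows by a change of variables.

If $d(P,Q)=\rho$, the nearest point projection between the local leaves of $P$ and $Q$ preserves volume and densities up to a factor $1+O(\rho^\alpha)$. It is $O(\rho^\alpha)$-close to the companion map, a homeomorphism that sends $P$ to $Q$ and $f^{-1}P_j$ to $f^{-1}Q_j$. So (3) follows from (1).
\end{proof}

Thus $\cL F(P)=\sum_jp_j(P)F(P_j)$ defines a Markov chain on $\cX$, and $\cL$ preserves continuous functions. If $\nu$ is a stationary measure then its \emph{barycenter} $\int m_P\,d\nu(P)$ is a Gibbs $u$-state.

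Let $\xi_P(z)=\sum_{k\ge1}\big(\psi(f^{-k}z)-\psi(f^{-k}x_P)\big)$ for $z\in P$. These functions are uniformly bounded. For $|a|=n$, the number
\begin{equation}\label{eq.S}
S_a=S_a(P)=\psi_n(z)+\xi_P(z)-\xi_{P_a}(f^nz)
\end{equation}
does not depend on $z\in f^{-n}P_a$, and it is additive under concatenation of words.

\begin{lemma}\label{l.mean}
Suppose all Gibbs $u$-states supported in a minimal set $K$ have $\lambda^c>\lambda$. Then there is $n_0$ such that $\sum_{|a|=n_0}p_a(P)S_a(P)\ge\lambda n_0$ for every plaque $P\subset K$.
\end{lemma}

\begin{proof}
Otherwise, for each $n$, average the first $n$ distributions of the chain started at a plaque where the inequality fails for $n_0=n$. Any accumulation point is stationary, and its barycenter has $\lambda^c\le\lambda$.
\end{proof}

\section{Minimal sets}\label{s.minimal}

Throughout this section $K$ is a minimal set.

\subsection{Finiteness}

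The next proposition is essentially contained in \cite{HHTU,UVY}. The second half of the proof is an argument from \cite{BDU}.

\begin{proposition}\label{p.finite}
The set $K$ is a finite union of minimal sets of the action $h^u$, cyclically permuted by $f$. There are finitely many minimal sets.
\end{proposition}

We call these $h^u$-minimal sets the \emph{components} of $K$.

\begin{proof}
The $h^u$-invariant probabilities on $K$ form a non-empty compact convex set preserved by $f$. So one of them, $m$, is $f$-invariant. It projects to Haar measure, and its conditional measures on center leaves are invariant under unstable holonomies.

Suppose the center exponent is non-negative $m$-almost everywhere. By the invariance principle of Avila, Viana~\cite[Section~4]{AV}, the conditional measures are then invariant under stable holonomies too. Since Haar measure has local product structure, they have a continuous version, everywhere invariant under $f$, $h^u$ and $h^s$. By accessibility they have full support and no atoms. So they define a free circle action along the center leaves that commutes with $f$, $h^u$ and $h^s$. The rotated copies of an $h^u$-minimal set $K_0$ partition $N$. This defines a continuous map from $N$ onto the quotient of the circle by the stabilizer of $K_0$, which semiconjugates $f$ to a rotation. The map is therefore constant on strong stable leaves as well as on strong unstable ones. Hence it is constant and $K_0=N$. Both claims follow in this case.

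Otherwise, some ergodic component of $m$ has negative center exponent. Katok's closing lemma~\cite{Kat} gives a periodic point $p$, contracting along $E^c$, whose stable manifold meets a strong unstable leaf of $K$. Then $p\in K$. Let $O$ be the set of points whose strong unstable leaf meets the stable manifold of the orbit of $p$. It is open, invariant and $\cW^u$-saturated. So it contains $K$ and is disjoint from the other minimal sets. By compactness, all leaves in $K$ meet a fixed compact part of that stable manifold. Applying this to the backward iterates of an $h^u$-minimal set $K_0\subset K$, we see that $K_0$ meets the orbit of $p$. This proves the first claim. A Hausdorff limit of pairwise distinct minimal sets would contain a minimal set $K$, and most of them would meet the corresponding $O$. This proves the second claim.
\end{proof}

\subsection{Non-integrability}

\begin{lemma}\label{l.split}
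If $x,x'\in K$ and $v(x,x')\ne0$ then $\Delta(y,y')$ is not identically zero on $\cW^u(x)$. Consequently, there are $R\ge\|Df\|$ and $c_*>0$ such that
$$
\max_{y\in B^u(x,R)}|\Delta(y,y')|\ge c_*
\quad\text{whenever } x,x'\in K \text{ and } e^{-\chi}\le|v(x,x')|\le1.
$$
\end{lemma}

\begin{proof}
Let $Z_v$ be the set of $x\in K$ such that $h^s_vx\in K$ and $h^u_wh^s_vx=h^s_vh^u_wx$ for all $w$. It is compact and $h^u$-invariant, and $f(Z_v)=Z_{Av}$. We must show that it is empty for $v\ne0$. If not, some component $K_0$ is contained in $Z_v$ for arbitrarily small $v\neq0$. For these, $h^s_vK_0$ is a component close to $K_0$, and so it equals $K_0$. Therefore the closed subgroup
$$
\{v\in\EE^s: K_0\subset Z_v \text{ and } h^s_vK_0=K_0\}
$$
is not discrete, and so it is $\EE^s$. By accessibility $K_0=N$, and then the two actions commute. But an orbit of the resulting $\RR^d$ action meets each center leaf in a countable set, which contradicts accessibility. The last claim follows by compactness.
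\end{proof}

\begin{lemma}\label{l.notflat}
Every $x\in K$ is accumulated by points of $K$ that lie in $\cW^{cs}_{loc}(x)\setminus\cW^s_{loc}(x)$.
\end{lemma}

\begin{proof}
Suppose not, and let $K_0$ be the component of $x$. Using $h^u$, we see that $\pi\mid K_0$ is injective near $x$. Finitely many $h^u$-translates of any compact neighborhood in $K_0$ cover $K_0$, so the image of such a neighborhood has non-empty interior in $\TT^d$. Thus $\pi\mid K_0$ is a local homeomorphism at some point and, by minimality, at every point. Hence $K_0$ is a torus that finitely covers $\TT^d$.

The lift through $x$ of a short stable segment lies in $\cW^s_{loc}(x)$, by assumption. Iterating it backward and taking a limit, we find a whole strong stable leaf in $K_0$. This leaf is a lift of a stable line of $A$, so it is dense in $K_0$. Then $K_0\ne N$ is saturated by both strong foliations, a contradiction.
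\end{proof}

\subsection{Crossing}

Fix a center unstable leaf $\cW^{cu}(x)$, and identify its universal cover with $\EE^u\times\RR$, the second factor being the center direction. For $x'\in\cW^{cs}(x)$, the projection of $\cW^u(x')$ lifts to graphs of continuous functions on $\EE^u$. When $x'\in K$ we call them \emph{$K$-graphs}. Two graphs \emph{cross} if each is somewhere strictly above the other. By (H2), this does not depend on the leaf to which we project. Crossing is a version of the $s$-transversality of Avila, Crovisier, Wilkinson~\cite{ACW}.

\begin{proposition}\label{p.cross}
Suppose $K$ supports an ergodic Gibbs $u$-state with $\lambda^c\ge0$. Then there are two $K$-graphs that cross. Moreover, there is an open set $O$ meeting $K$ such that, for every $z\in O$, the limit set $\omega(z)$ is disjoint from all other minimal sets.
\end{proposition}

\begin{proof}
The state has positive entropy, and its Pesin stable manifolds are the strong stable leaves. By Ledrappier, Young~\cite{LY}, its conditional measures on them have no atoms. So $K$ contains three distinct points $x_1$, $x_2$, $x_3$ in one strong stable leaf. They give graphs $\gamma_1$, $\gamma_2$, $\gamma_3$ through a common point, which are pairwise distinct by Lemma~\ref{l.split}.

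Suppose no two $K$-graphs cross. Then we may assume $\gamma_1\le\gamma_2\le\gamma_3$. If $y\in K\cap\cW^{cs}_{loc}(x_2)$ is close to $x_2$, its graph is somewhere above $\gamma_1$ and somewhere below $\gamma_3$. Hence it lies between them and goes through the common point. This means that $y\in\cW^s_{loc}(x_2)$, contradicting Lemma~\ref{l.notflat}.

Now let $\gamma$ and $\gamma'$ be crossing $K$-graphs, with $\gamma(0)<\gamma'(0)$. By Lemma~\ref{l.notflat} there is a $K$-graph $\gamma''$ with $\gamma''(0)\ne\gamma(0)$, as close to $\gamma$ on compact sets as we like. It also crosses $\gamma'$. Exchanging $\gamma$ and $\gamma''$ if necessary, we have $\gamma(0)<\gamma''(0)<\gamma'(0)$. Let $O$ be the union of the strong stable leaves through the points strictly between $\gamma$ and $\gamma'$. It is open and it meets $K$.

Let $z$ be between $\gamma$ and $\gamma'$, and suppose $f^{n_i}z$ converges to a point $y$ in another minimal set $K'$. For large $i$, the graphs $f^{n_i}\gamma$ and $f^{n_i}\gamma'$ lie entirely in a small neighborhood of $K$. The leaf $\cW^u(y)$ projects, by a small stable holonomy, to a graph that passes near $f^{n_i}z$ and lies entirely in a small neighborhood of $K'$. This graph is disjoint from the other two, and it is between them at one point. That is impossible, since they cross.
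\end{proof}

\subsection{Positive Gibbs $u$-states}

Given the crossing, the following is a version of \cite[Theorem~C]{ACW}. We include a proof in our setting.

\begin{proposition}\label{p.disk}
If all Gibbs $u$-states supported in $K$ have $\lambda^c>0$ then $K$ contains a center arc, and hence a center unstable disk.
\end{proposition}

\begin{proof}
By compactness and Lemma~\ref{l.mean}, every plaque in $K$ has a descendant of generation $n_0$ with $S_a\ge c$. Iterating, every plaque in $K$ contains an \emph{expanding point}, that is, a point $z$ with $\psi_n(f^iz)\ge cn-C$ for all $i,n\ge0$. By (H3), a very short center arc through such a point grows under iteration to length $\asymp\tau$ with distortion $1+O(\tau^\alpha)$, for any given small $\tau$.

Call \emph{$q$-chain} a sequence of configurations $y_0<\dots<y_q$ of points of $K$, in center arcs whose lengths tend to $0$, such that the ratios between the gaps tend to $1$. It suffices to show that $q$-chains exist for all $q$. Indeed, we can then move them to expanding points by $h^u$, expand them to a fixed length, and let $q\to\infty$.

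The case $q=0$ is trivial. Take a $q$-chain, and let $\rho\to0$ be its first gap (any sequence if $q=0$). Bounded iterates and bounded holonomies preserve chains. So, by Proposition~\ref{p.finite}, we may suppose that the graph of $y_q$ is close to one of two fixed crossing $K$-graphs. Slide the configuration by a bounded $h^u_w$. By the intermediate value theorem, we reach a position where the other graph provides a point $y_{q+1}>y_q$ whose distance to $y_q$ equals the first gap (equals $\rho$ if $q=0$). This point is the projection of a point of $K$, with bounded $v$.

By (H1), the ratios remain $1+o(1)$ if we slide further within a ball of radius $\rho^C$. So we may suppose that $f^ny_q$ is an expanding point for some $n\asymp\log(1/\rho)$. Iterate until the length of the configuration first exceeds $n^{-2/\alpha}$. By (H3) the distortion is $1+o(1)$. This takes at least $c\log(1/\rho)$ iterates, so now $|v|\le\rho^c$. As every power of $\rho$ is negligible compared with $n^{-2/\alpha}$, we can slide once more, to an expanding point, keeping the ratios $1+o(1)$. Expand to length $\asymp\tau$ and let $\rho\to0$. In the limit we get $q+2$ points of $K$ in a center arc of length $\asymp\tau$, with ratios $1+O(\tau^\alpha)$. Letting $\tau\to0$ gives a $(q+1)$-chain.
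\end{proof}

\section{Regularity of small offsets}\label{s.regularity}

In general the offset between two strong unstable leaves is only H\"older. We prove that, where it is small on a whole unit ball, it is almost constant relative to its own bound at scales that are only slightly small. Let $K$ be a minimal set.

\begin{proposition}\label{p.reg}
For every $\vep\in(0,1)$ there is $\beta>0$ such that the following holds for all small $\delta>0$. Let $x\in K$ and $x'\in\cW^{cs}(x)$ satisfy $|v(x,x')|\le\delta^\vep$ and $|\Delta(y,y')|\le\delta$ for all $y\in B^u(x,1)$. Then
$$
|\Delta(y_1,y_1')-\Delta(y_2,y_2')|\le\delta^{1+\beta}
$$
for all $y_1,y_2\in B^u(x,1)$ at distance at most $\delta^\vep$.
\end{proposition}

\subsection{Templates}

We study the jets of stable leaves along an unstable leaf. Such templates, and the principle that they are either smooth or far from smooth, come from Tsujii, Zhang~\cite{TZ1} and Eskin, Potrie, Zhang~\cite{EPZ}. The version below does not use normal forms, which is why $E^u$ may have any dimension.

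Let $B$ be the closed unit ball in $\RR^{\dim E^u}$, and let $j\ge1$. A \emph{$j$-chart} at $x$ is a $C^\infty$ system of coordinates $(u,\theta,s)\in2B\times[-r_0,r_0]^2$ such that:
\begin{itemize}
\item $\{\theta=s=0\}$ is the ball $B^u(x,2)$, in normal coordinates;
\item along this ball, $E^{cu}=\ker ds$ and $d\theta$ is positive on $E^c$;
\item the strong stable leaf of $(u,0,0)$ has the form
\begin{equation}\label{eq.template}
s\mapsto\big(u+O(s),\ T(u)s^j+O(s^{j+1}),\ s\big).
\end{equation}
\end{itemize}
The function $T$ is the \emph{template} of the chart. A \emph{$j$-atlas} is a $C^\infty$ compact family of $j$-charts at points of $K$, with a common $r_0$ and with at least one chart at each point of $K$. By (H1), its templates are uniformly H\"older and depend continuously on the chart.

There is a $1$-atlas. Indeed, $Df$ contracts the lines in $TN/E^u$ near $E^{cu}/E^u$, while $f$ expands the unstable leaves. So $E^{cu}$ is uniformly $C^\infty$ along these leaves, by the $C^r$ section theorem~\cite{HPS}.

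\begin{lemma}\label{l.dichotomy}
Given a $j$-atlas, either there is a $(j+1)$-atlas, or there are $r$ and $M$ with the following property. For every chart of the atlas, every ball $B'\subset B$ of sufficiently small radius $\rho$, and every function $F$ with $\|F\|_{C^r(B')}\le1/\rho$,
\begin{equation}\label{eq.rough}
\sup_{B'}|T-F|\ge\rho^M.
\end{equation}
\end{lemma}

\begin{proof}
Let $G=(G_u,G_\theta,G_s)$ be the expression of $f$ in two charts, with templates $T$ and $T_1$. On $\{\theta=s=0\}$ we have $G_\theta=G_s=\partial_\theta G_s=0$. Let $e_i(u)$ be the Taylor coefficients of $s\mapsto G_\theta(u,0,s)$. Since $G$ maps curves of the form \eqref{eq.template} to curves of that form, comparing the terms of orders $1,\dots,j$ in turn gives $e_i\equiv0$ for $i<j$ and
$$
(T_1\circ G_u)\,(\partial_sG_s)^j=(\partial_\theta G_\theta)\,T+e_j
\quad\text{on }\{\theta=s=0\}.
$$
In other words, $T_1=\cT T$, where $\cT F=\Lambda\cdot(F\circ g)+H$. Here $g$ is $f^{-1}$ in the coordinates $u$, so that $\|Dg\|\le\lambda<1$, and $g$, $\Lambda$, $H$ are uniformly bounded in every $C^k$ norm. Let $C_0\ge1$ be a bound for $|\Lambda|$, and fix $r\ge2$ with $C_0\lambda^{r-1}\le1/4$. When $g(2B)\subset2B$, the chain rule and interpolation give
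\begin{equation}\label{eq.LY}
\|\cT F\|_{C^k}\le\tfrac12\|F\|_{C^k}+C_k\big(\|F\|_{C^0}+1\big)
\quad\text{for every } k\ge r.
\end{equation}

Suppose that for every $M$ the inequality \eqref{eq.rough} fails with arbitrarily small $\rho$. Apply the operators $\cT$ to $F$, using charts centered along the orbit of the center of $B'$. After $O(\log(1/\rho))$ steps we have a function on all of $2B$, with $C^r$ norm at most $\rho^{-C}$, which is $\rho^{M-C}$-close to the template. By \eqref{eq.LY}, after $O(\log(1/\rho))$ further steps its $C^r$ norm is bounded, and it is $\rho^{M-C'}$-close to the template. The constant $C'$ does not depend on $M$. We take $M>C'$, which also keeps the $C^0$ norms bounded along the way. Letting $\rho\to0$, we obtain a chart whose template is $C^{r-1}$.

Let $y$ be near the center of this chart, in its unstable ball, and let $F$ be the Taylor polynomial of the template at $y$, of degree $r-2$. After $n$ steps along the orbit of $y$, the image of $F$ is within $C(C_0\lambda^{r-1})^n$ of the template on $2B$. By \eqref{eq.LY} these images are bounded in every $C^k$ norm, uniformly in $y$ and $n$. The iterates of a strong unstable disk in $K$ accumulate on all of $K$, by minimality. So at each point of $K$ there is a chart whose template is $C^\infty$, with uniform bounds. Replacing $\theta$ by $\theta-T(u)s^j$ in these charts, and taking the closure, we get a $(j+1)$-atlas.
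\end{proof}

\subsection{Proof of Proposition~\ref{p.reg}}

We use the following consequence of the usual interpolation inequalities and Taylor's formula. Suppose $\|F\|_{C^k}\le C$ on $\frac32B$, and $|F|\le C\tau$ on a concentric ball $B_1$ with radius in $[1/2,1]$, where $\tau$ is small. Then
\begin{equation}\label{eq.interp}
|D^iF|\le C_k\tau^{1-i/k}\quad\text{on the $\tau^{1/k}$-neighborhood of $B_1$, for } 0\le i\le k.
\end{equation}

Let $v=v(x,x')$. By (H1) there is $\vep_1\in(0,\vep]$ such that $h^s_v$ moves points by at most $\delta^{2\vep_1}$. By Lemma~\ref{l.dichotomy} we may fix a $j$-atlas such that either $j\ge1/\vep_1$ or \eqref{eq.rough} holds. Constants may depend on this atlas. We work in a chart at $x$.

Near $x'$, the leaf $\cW^u(x')$ is a graph $u\mapsto(u,\Theta(u),\Sigma(u))$ over $\frac32B$, uniformly bounded in every $C^k$ norm. For $y=(u,0,0)$ with $u\in B$, let $u'$ be the first coordinate of the companion $y'$, and let $s(u)$ be the last coordinate of $h^s_vy$. Write $\Delta(u)=\Delta(y,y')$ and $\sigma=\max_B|s(u)|\le\delta^{\vep_1}$. By (H2), the points $h^s_vy$ and $y'$ are joined by a center arc of signed length $\Delta(u)(1+O(\delta^{\alpha\vep_1}))$. Since $E^c$ is H\"older, \eqref{eq.template} gives
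\begin{equation}\label{eq.three}
\begin{aligned}
u'&=u+O(\sigma+\delta),\qquad \Sigma(u')=s(u)+O(\delta^{1+\alpha\vep_1}),\\
\Theta(u')&=T(u)s(u)^j+\kappa(u)\Delta(u)+O(\sigma^{j+1}+\delta^{1+\alpha\vep_1}).
\end{aligned}
\end{equation}
Here $\kappa(u)$ is the value of $d\theta$ on the unit center vector at $y$. It is H\"older and bounded away from zero. The map $u\mapsto u'$ is continuous and close to the identity, so its image contains $B_1=(1-C(\sigma+\delta))B$.

Let $\vep_2=\alpha\vep_1/4$. We claim that
\begin{equation}\label{eq.claim}
\sigma^j\le\delta^{1-\vep_2}.
\end{equation}
This is clear if $j\ge1/\vep_1$. So assume \eqref{eq.rough}, and suppose \eqref{eq.claim} fails. Then $\delta\le\sigma^{j+\vep_2}$, and \eqref{eq.three} gives
$$
|\Sigma|\le2\sigma\quad\text{and}\quad\Theta=T\,\Sigma^j+O(\sigma^{j+\vep_2})\quad\text{on } B_1.
$$
Fix a large $k$. By \eqref{eq.interp}, $|D^i\Sigma|\le C\sigma^{1-i/k}$ and $|D^i\Theta|\le C\sigma^{j-ij/k}$ on a ball containing all the points $u'$. Let $\rho=\sigma^{2rj/k}$. There is a point $u'$ with $|\Sigma(u')|\ge3\sigma/4$, and there is a ball $B'\subset B_1$ of radius $\rho$ within distance $O(\rho)$ of it. On $B'$ we have $|\Sigma|\ge\sigma/2$. So $F=\Theta/\Sigma^j$ satisfies
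$$
\|F\|_{C^r(B')}\le C\sigma^{-rj/k}\le1/\rho
\quad\text{and}\quad
\sup_{B'}|T-F|\le C\sigma^{\vep_2}.
$$
For $k>2rjM/\vep_2$ and small $\delta$, this contradicts \eqref{eq.rough}. The claim is proved.

Now let $\bar\sigma=\delta^{(1-\vep_2)/j}$, so that $\bar\sigma\ge\max\{\sigma,\delta\}$. By \eqref{eq.three}, $|\Sigma|\le C\bar\sigma$ and $|\Theta|\le C\bar\sigma^j$ on $B_1$. Using \eqref{eq.interp} with $k$ large, we get $|D\Sigma|\le\bar\sigma\delta^{-\vep_2}$ and $|D\Theta|\le\bar\sigma^j\delta^{-\vep_2}$ on a ball containing all the points $u'$. When $y$ moves by at most $\delta^\vep$, the point $u'$ moves by $O(\delta^{\vep_1})$. Then $s(u)$ changes by $O(\bar\sigma\delta^{\alpha\vep_1-\vep_2})$, and both $\Theta(u')$ and $T(u)s(u)^j$ change by
$$
O(\bar\sigma^j\delta^{\alpha\vep_1-\vep_2})=O(\delta^{1+\alpha\vep_1/2}).
$$
The error term in the last line of \eqref{eq.three} obeys the same bound. Hence so does the change in $\kappa\Delta$, and then the change in $\Delta$. The proposition follows with $\beta=\alpha\vep_1/3$.\qed

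\section{Zero Lyapunov exponent case}\label{s.zero}

In this section we prove Theorem~\ref{t.D}. Let $K$ and $\mu_0$ be as in its statement.

\subsection{Following the same itinerary}

Let $L\ge\max\{1,\chi\}$ be a bound for $|\psi|$, and for $|S_j|$ and $|\log p_j|$ when $j$ is a letter. Let $c_0=\chi/(100L)$. A triple $(P,Q,\ell)$ is \emph{admissible} if $P$ and $Q$ are plaques over the same rectangle, $P\subset K$, and
$$
|v(P,Q)|\le e^{-c_0\ell}\quad\text{and}\quad|\Delta(z,z')|\le e^{-\ell+\xi_P(z)}\ \text{ for all } z\in P,
$$
where $z'\in Q$ is the companion of $z$. We call $\ell$ the \emph{depth}. Below, $p_a$ and $S_a$ always refer to the plaque $P$.

\begin{lemma}\label{l.track}
There is $\gamma\in(0,1/100)$ such that the following holds for large $\ell$. Let $(P,Q,\ell)$ be admissible, and let $a$ be a word with $|a|\le\ell^2$ and $S\le\ell/2$ on all its prefixes. Then $(P_a,Q_a,\ell-S_a-e^{-3\gamma\ell})$ is admissible, and
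$$
d(P_a,Q_a)\le e^{-3\gamma\ell}\quad\text{and}\quad|p_a(Q)/p_a(P)-1|\le e^{-3\gamma\ell}.
$$
\end{lemma}

\begin{proof}
By (H3), \eqref{eq.S} and induction, the offsets stay below $Ce^{-\ell/2}$, and the accumulated error in their logarithms is $O(\ell^2e^{-\alpha\ell/2})$. The condition on $v$ persists because $c_0L\le\chi$. The plaques remain $O(e^{-\alpha c_0\ell})$-close, so Lemma~\ref{l.chain}(3) gives the last estimate.
\end{proof}

\subsection{Exchanging itineraries}

Given $\eta$ and $\ell$, call a word \emph{flat} if $|S|\le\eta\ell$ on all its prefixes. The next proposition gives pairs of itineraries whose exchange increases the total depth.

\begin{proposition}\label{p.swap}
There are $\eta\in(0,1/4)$ and $C_1\ge2$ such that the following holds for large $\ell$, with $t=\lceil C_1\ell\rceil$. Let $(P,Q,\ell)$ be admissible, and suppose the flat words of length $t$ have total probability at least $1/2$. Then there are $n\in[\ell,2t]$ and weights $\zeta(a,b)\ge0$ on the pairs of words of length $n$ such that:
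\begin{enumerate}
\item $\sum_{a,b}\zeta(a,b)=2e^{-\gamma\ell}$, and $\sum_b\big(\zeta(a,b)+\zeta(b,a)\big)\le p_a/2$ for every $a$;
\item if $\zeta(a,b)>0$ then $S<\ell/3$ on all prefixes of $a$ and $b$, and there are $\ell_1,\ell_2\in[\ell/2,2\ell]$ such that $(P_a,Q_b,\ell_1)$ and $(P_b,Q_a,\ell_2)$ are admissible and
$$
\ell_1+\ell_2\ge(\ell-S_a)+(\ell-S_b)+1.
$$
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\vep>0$ be small compared with $\gamma$, as specified in Step~4. Let $\beta\le1/10$ be given by Proposition~\ref{p.reg} for $\vep'=\vep\min\{\chi,1\}/2$, and let $\eta=\beta/20$. The constant $C_1$ is taken large.

\smallskip
\emph{Step 1: pairs of words that end close together.}
For $z\in P$, let $J(z)$ be the short oriented center arc from $z$ to the projection of its companion in $Q$. For $|a|=t$, let $z_a=f^{-t}(x_{P_a})$. By (H1), the signed length of $J$ varies by less than $e^{-2\ell}$ on sets of diameter $Ce^{-ct}$, such as $f^{-t}P_a$.

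If $a$ is flat and $|J(z_a)|\le e^{-(1+\eta)\ell}$, it follows that $(P_a,Q_a,\ell-S_a+1)$ is admissible. If these words have probability at least $1/8$, we take $n=t$ and $\zeta(a,a)$ proportional to $p_a$ on them, and we are done. Otherwise we discard them. We also discard the words for which $z_a$ is $e^{-\ell}$-close to $\partial P$. By Lemma~\ref{l.chain}(1), the remaining flat words have probability at least $1/3$.

Divide them into \emph{cells}, according to the orientation of $J(z_a)$ and the position of $P_a$ in $\cX$ up to a precision $e^{-C\ell}$. By (H1) we can choose this precision so that, for $a$ and $b$ in the same cell, the offset of $\cW^u(x_{P_b})$ is at most $e^{-2\ell}$ on $B^u(x_{P_a},R)$. Here $R$ is as in Lemma~\ref{l.split}. There are at most $e^{C\ell}$ cells, with $C$ independent of $C_1$. For $a$ and $b$ in the same cell, let $\zeta_0(a,b)$ be $p_ap_b$ divided by the probability of the cell. Both marginals of $\zeta_0$ are bounded by $(p_a)$.

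The last $\lfloor t/2\rfloor$ letters of $b$ confine the stable coordinate of $P_b$ to a copy of some $V_i$ scaled by a factor $\asymp e^{-\chi t/2}$, and these copies have disjoint interiors. So, given $a$, the words $b$ with $|v(P_a,P_b)|\le e^{-\chi t/2}$ have a bounded number of such endings. By Lemma~\ref{l.chain}(2) their total probability is $O(e^{-ct})$. Summing over the cells, these pairs have $\zeta_0$-mass $O(e^{C\ell-ct})$, and we discard them. Mass at least $1/4$ remains. In Steps 2 to 4 we fix a remaining pair $(a,b)$.

\smallskip
\emph{Step 2: the last time two arcs are apart.}
Let $x_k=f^kz_a$, $x_k'=f^kz_b$ and $v_k=v(x_k,x_k')$. Let $k_0$ be the first time with $|v_{k_0}|\le1$. Then $t/2<k_0\le t$ and $|v_{k_0}|>e^{-\chi}$. Let $D=f^{-k_0}B^u(x_{k_0},R+1)$. Both $D$ and the set $D'$ of its companions near $z_b$ have diameter $O(e^{-ct})$. So they are contained in $P$, the orientation of $J$ is constant on $D\cup D'$, and $|J|$ varies by a factor at most $2$ on each of them.

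For $k\ge k_0$ and $y\in f^kD$, with companion $y'\in f^kD'$, define two arcs in $\cW^c(y)$:
$$
I(y)=f^kJ(f^{-k}y)\quad\text{and}\quad I'(y)=h^s_{-v_k}f^kJ(f^{-k}y').
$$
They have the same orientation. Their initial points come from $P$ and their final points come from $Q$. We say that they \emph{overlap} if their interiors meet. This property is invariant under $f$. By flatness, bounded distortion, (H2) and (H3),
\begin{equation}\label{eq.lengths}
e^{-(1+3\eta)\ell}\le|I|,|I'|\le e^{-(1-3\eta)\ell}\quad\text{on } B^u(x_k,R+1), \text{ for } k_0\le k\le t.
\end{equation}
By the choice of the cells, the arcs overlap everywhere on $B^u(x_t,R)$. By Lemma~\ref{l.split}, they fail to overlap somewhere on $B^u(x_{k_0},R)$. From now on, $k$ is the last time before $t$ at which overlap fails somewhere on $B^u(x_k,R)$. Since $R\ge\|Df\|$, the arcs overlap everywhere on $B^u(x_k,1)$.

\smallskip
\emph{Step 3: a ball of contact.}
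Let $n_1=\lceil\vep\ell\rceil$. Join $x_k$ to a point without overlap by a path in $B^u(x_k,R)$, and move the center of a unit ball along the image of this path under $f^{n_1}$. These balls stay in $f^{n_1}B^u(x_k,R+1)$, and on the initial one the arcs overlap everywhere. Let $B_*$ be the first ball for which this fails. Then the closed arcs $I$ and $I'$ intersect at every point of $B_*$, and there is $y_*\in B_*$ where the final point of one is the initial point of the other.

Let $\delta=\max_{B_*}(|I|+|I'|)$. By \eqref{eq.lengths}, $e^{-1.1\ell}\le\delta\le e^{-0.9\ell}$. The two arcs at $y_*$ are adjacent, so the last $n_1$ iterates changed the ratio of their lengths by a factor $1+o(1)$. Hence this ratio and its inverse are at most $2e^{6\eta\ell}$. By bounded distortion, each length varies by a bounded factor on $B_*$. Therefore
\begin{equation}\label{eq.product}
|I|\,|I'|\ge c\,\delta^2e^{-6\eta\ell}\quad\text{on } B_*.
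\end{equation}

The initial point of $I(y)$ is $y$. The other three endpoints are the projections of the companions of $y$ in three strong unstable leaves. For each of these leaves $|v|\le2e^{-\chi n_1}\le\delta^{\vep'}$, and the offset is at most $\delta$ on $B_*$. By Proposition~\ref{p.reg}, on the set
$$
\Omega=B_*\cap B^u(y_*,\delta^{\vep'})
$$
each offset differs from its value at $y_*$ by at most $\delta^{1+\beta}$. Consider the two \emph{crossed distances}: from the initial point of $I$ to the final point of $I'$, and from the initial point of $I'$ to the final point of $I$. One of them vanishes at $y_*$. So, throughout $\Omega$, that one is at most $2\delta^{1+\beta}$ and the other is at most $\delta$.

\smallskip
\emph{Step 4: the words to be exchanged.}
The set $\Omega$ contains a ball of radius $\frac12e^{-\vep\ell}$. There is a word such that all descendants whose words end with it have stable coordinate in a fixed compact subset of the interior of some $V_i$. The transition matrix is primitive. So, for some $n_2=O(\vep\ell)$ independent of $(a,b)$, there is a word $a'$ of length $k+n_1+n_2$ with that ending and with $P_{a'}\subset f^{n_2}\Omega$. Since $v_{k+n_1+n_2}$ is very small, the companions $y'$ of the points of $P_{a'}$ form a plaque over the same rectangle. It is contained in $f^{k+n_1+n_2}P$ and meets the interior of that rectangle, so it is a descendant $P_{b'}$. We fix $\vep$ so that
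\begin{equation}\label{eq.eps}
L(n_1+n_2)\le\gamma\ell/2.
\end{equation}

Let $n_3=\lceil\ell/(50L)\rceil$ and $n=k+n_1+n_2+n_3$. We claim that (2) holds for the pair $(a'e,b'e)$, for every continuation $e$ of length $n_3$. On prefixes of these words, $S\le\eta\ell+C+L(n_1+n_2+n_3)<\ell/3$. The last $n_3$ iterates make $|v|\le e^{-2c_0\ell}$ for both crossed pairs of plaques, which is enough for any depth up to $2\ell$.

Let $E$ be the center derivative of $f^{n_2+n_3}$ at a point of $f^{-n_2-n_3}P_{a'e}$. Then $|\log E|\le\ell/10$. The arc $I\cup I'$ remains exponentially short during these iterates, so the lengths of its subarcs are multiplied by $\asymp E$. By Step~3, we can take for $\ell_1$ and $\ell_2$, in the appropriate order, the numbers
$$
-\log(\delta^{1+\beta}E)-C\quad\text{and}\quad-\log(\delta E)-C.
$$
Both lie in $[\ell/2,2\ell]$. Admissibility of $(P,Q,\ell)$ gives $|I|E\le Ce^{-\ell+S_{a'e}}$ and $|I'|E\le Ce^{-\ell+S_{b'e}}$. Together with \eqref{eq.product}, this yields
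$$
\ell_1+\ell_2\ge2\ell-S_{a'e}-S_{b'e}+(0.9\beta-6\eta)\ell-C.
$$
Since $6\eta=0.3\beta$, the claim follows.

\smallskip
\emph{Step 5: the weights.}
Some value of $k$ occurs for pairs $(a,b)$ of total $\zeta_0$-mass at least $1/(4t)$. We keep only these. Each of them, with each $e$, contributes the weight $\zeta_0(a,b)\,p_e(P_{a'})$ to the pair $(a'e,b'e)$. Let $\zeta_1$ be the sum of the contributions.

If $(a,b)$ leads to $a'$, then $P_{a|k}$ is at bounded leaf distance from $P_{a'|k}$. So, given $a'$, there are boundedly many possibilities for $a|k$, each with probability $\asymp p_{a'|k}\le e^{L(n_1+n_2)}p_{a'}$. The same is true for $b$ and $b'$. Moreover $p_e(P_{a'})\asymp p_e(P_{b'})$ by Lemma~\ref{l.chain}(3), because these plaques remain exponentially close along $e$. By \eqref{eq.eps}, both marginals of $\zeta_1$ are therefore at most $Ce^{\gamma\ell/2}$ times the word probabilities. Its total mass is at least $1/(4t)$. So the multiple $\zeta$ of $\zeta_1$ with total mass $2e^{-\gamma\ell}$ satisfies (1).
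\end{proof}

\subsection{One block of the coupling}

A \emph{stopping set} for $P$ is a finite set $\cA$ of non-empty words such that every infinite itinerary from $P$ has exactly one prefix in $\cA$. Define
$$
\Phi(\ell)=\ell+e^{-\gamma\ell}.
$$

\begin{proposition}\label{p.block}
For every admissible $(P,Q,\ell)$ with $\ell$ large, there are a stopping set $\cA$ and a random triple $(a,b,\ell')\in\cA\times\cA\times[0,\infty)$, taking finitely many values, such that:
\begin{enumerate}
\item words in $\cA$ have length at most $2t$, and $S\le\ell/2$ on their prefixes;
\item $a$ has law $(p_a(P))_{a\in\cA}$ and $b$ has law $(p_b(Q))_{b\in\cA}$;
\item $\ell'\le\ell+L|a|$, and either $\ell'=0$ or $(P_a,Q_b,\ell')$ is admissible;
\item $\Ex[\Phi(\ell')+S_a]\ge\Phi(\ell)$ and $\Ex[(\ell'+S_a-\ell)^+]\le1/\ell$.
\end{enumerate}
\end{proposition}

\begin{proof}
For any $\cA$ satisfying (1), define the \emph{diagonal coupling} as follows. Give mass $\min\{p_a(P),p_a(Q)\}$ to $(a,a,\ell-S_a-e^{-3\gamma\ell})$, and couple what is left arbitrarily, with $\ell'=0$. By Lemma~\ref{l.track} the mass left is at most $e^{-3\gamma\ell}$. So this coupling satisfies (2), (3), and
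\begin{equation}\label{eq.diag}
\ell'+S_a\le\ell\quad\text{and}\quad\Ex[\ell'+S_a]\ge\ell-e^{-2\gamma\ell}.
\end{equation}

Suppose first that flat words of length $t$ have probability at least $1/2$. Take $n$ and $\zeta$ from Proposition~\ref{p.swap}, and stop at length $n$ or as soon as $S\ge\ell/3$. For each pair $(a,b)$, remove mass $\zeta(a,b)$ from each of the diagonal entries at $a$ and at $b$, and give that mass to each of $(a,b,\ell_1)$ and $(b,a,\ell_2)$. This is possible by Proposition~\ref{p.swap}(1), and it preserves (2) and (3). It increases $\Ex[\ell'+S_a]$ by at least $2e^{-\gamma\ell}$. With \eqref{eq.diag} and $\Phi(\ell')\ge\ell'$, this gives the first part of (4). The second expectation in (4) is $O(\ell e^{-\gamma\ell})$.

Now suppose that flat words have probability less than $1/2$. Stop at length $t$ or as soon as $S>\eta\ell$, and use the diagonal coupling. Lemma~\ref{l.mean} applies with $\lambda=-\eta/(4C_1)$. So $S-\lambda n$, observed at the times $n$ that are multiples of $n_0$, is a submartingale with bounded increments. By Azuma's inequality, the probability that $S$ goes below $-\eta\ell$ by time $t$ tends to $0$ as $\ell\to\infty$, uniformly in $P$. Hence $S_a>\eta\ell$ with probability at least $1/4$, and in that event $\ell'\le(1-\eta)\ell$. Thus
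$$
\Ex[e^{-\gamma\ell'}]\ge\tfrac14e^{-\gamma(1-\eta)\ell}\ge2e^{-\gamma\ell}.
$$
Together with \eqref{eq.diag}, this gives (4).
\end{proof}

\subsection{Proof of Theorem~\ref{t.D}}

Suppose $\mu\ne\mu_0$ is an ergodic Gibbs $u$-state with $K\subset\supp\mu$. Choose a continuous function $\varphi$ with
$$
\int\varphi\,d\mu<0\quad\text{and}\quad\int\varphi\,d\mu_0=2,
$$
and let $\bar\varphi(P)=\int\varphi\,dm_P$. We will follow a $\mu_0$-typical trajectory of the chain by plaques that are typical for $\mu$, restarting whenever the coupling is lost. The difference between the two integrals forces a positive frequency of restarts, whereas Proposition~\ref{p.block} forces frequency zero.

\smallskip
\emph{Step 1: a potential for $\mu$.}
Start the chain at a plaque almost all of whose points are in $B(\mu)$. A limit of its averaged distributions is a stationary measure $\nu$ with barycenter $\mu$. We use the argument of Hopf's maximal ergodic lemma. Let $W_0=0$ and $W_{n+1}=(\bar\varphi+\cL W_n)^+$. This sequence increases to a function $W:\cX\to[0,\infty]$ with
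\begin{equation}\label{eq.W}
W\ge\bar\varphi+\cL W.
\end{equation}
The integral of $\bar\varphi$ over $\{W_{n+1}>0\}$ is at least $\int(W_{n+1}-\cL W_n)\,d\nu\ge0$. So its integral over $\{W>0\}$ is non-negative, and hence $\nu(W=0)>0$. Fix a plaque $Q^*$ with $W(Q^*)=0$ and $m_{Q^*}(B(\mu))=1$. By \eqref{eq.W}, $W$ is finite on all descendants of $Q^*$. Let $\cY$ be the closure of the set of these descendants. It is forward invariant under the chain, and its plaques cover $\supp\mu$.

\smallskip
\emph{Step 2: a typical plaque for $\mu_0$.}
Take a strong unstable leaf in $K$ in which $B(\mu_0)$ has full volume. Some plaque of $\cY$ meets this leaf, and so is contained in it. Starting from that plaque, we get a stationary measure on $\{P\in\cY:P\subset K\}$ with barycenter $\mu_0$. Since $\mu_0$ is ergodic, we may pass to an ergodic component. By the ergodic theorem there is $P_0\in\cY$, contained in $K$, with the following property. If $(P_j)$ is the chain started at $P_0$, and $S(n)$ is the value of $S$ on its first $n$ letters, then almost surely
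$$
\frac1n\sum_{j<n}\bar\varphi(P_j)\to2\quad\text{and}\quad\frac{S(n)}n\to\lambda^c(\mu_0)=0.
$$
By bounded convergence,
\begin{equation}\label{eq.small}
\Ex\max_{k\le n}\Big|\sum_{j<k}(\bar\varphi(P_j)-2)\Big|=o(n)
\quad\text{and}\quad
\Ex\max_{k\le n}|S(k)|=o(n).
\end{equation}

\smallskip
\emph{Step 3: the coupled process.}
Fix $\ell_0$ so large that Proposition~\ref{p.block} applies for $\ell\ge\ell_0$, and that each block satisfies
\begin{equation}\label{eq.compare}
\Ex\sum_{j<|b|}\bar\varphi(Q_{b|j})\ge\Ex\sum_{j<|a|}\big(\bar\varphi(P_{a|j})-1\big).
\end{equation}
This inequality involves only the laws of $a$ and $b$. It follows from Lemma~\ref{l.track} and the continuity of $\bar\varphi$. By compactness, there is a finite set $\cQ$ of descendants of $Q^*$ such that every $P\in\cY$ contained in $K$ has some $Q\in\cQ$ with $(P,Q,\ell_0+2)$ admissible. Let $W^*=\max_\cQ W<\infty$.

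Start from such a triple $(P_0,Q,\ell_0+2)$. From each triple, run one block and move to $(P_a,Q_b,\ell')$. If $\ell'<\ell_0$, we \emph{restart}: we keep $P_a$, replace $Q_b$ by a suitable element of $\cQ$, and replace $\ell'$ by $\ell_0+2$. The concatenation of the words $a$ has the law of the chain started at $P_0$, and we measure time by its length.

Let $\tau$ be the first time $\ge n$ at which a block ends. Let $\cN$ be the number of restarts up to and including that time, and let $\ell_\tau$ be the depth then. There are at most $n$ blocks. By parts (1) and (3) of Proposition~\ref{p.block}, $n\le\tau\le Cn$.

By \eqref{eq.W} and \eqref{eq.compare}, the expectation of $W(Q)+\sum_j(\bar\varphi(P_j)-1)$ does not increase over a block. A restart increases $W(Q)$ by at most $W^*$. Since $W\ge0$, \eqref{eq.small} gives
\begin{equation}\label{eq.many}
W^*(1+\Ex\cN)\ge\Ex\sum_{j<\tau}(\bar\varphi(P_j)-1)\ge n-o(n).
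\end{equation}
On the other hand, the expectation of $\Phi(\ell)+S$ does not decrease over a block, and a restart increases $\Phi$ by at least $1$. So
\begin{equation}\label{eq.few}
\Ex\cN\le\Ex[\Phi(\ell_\tau)+S(\tau)]\le\Ex\ell_\tau+o(n).
\end{equation}

It remains to bound $\ell_\tau$. Fix $H\ge\ell_0+2$, and suppose $\ell_\tau>H$. Consider the last block that starts at depth at most $H$. It ends at depth at most $CH$, and no restart occurs from then on. Therefore
$$
\ell_\tau\le CH+2\max_{k\le Cn}|S(k)|+\sum(\ell'+S_a-\ell)^+,
$$
where the sum is over the blocks that start at a depth $\ell>H$. By Proposition~\ref{p.block}(4), the sum has expectation at most $n/H$. Since $H$ is arbitrary, $\Ex\ell_\tau=o(n)$. Then \eqref{eq.few} contradicts \eqref{eq.many}, and Theorem~\ref{t.D} is proved.\qed

\section{Construction of physical measures}\label{s.construction}

We now prove Theorem~\ref{t.C}. By Proposition~\ref{p.finite} there are finitely many minimal sets. To each of them we associate an ergodic Gibbs $u$-state $\mu_K$ supported in $K$, an invariant Borel set $G_K$, and an open set $O_K$ meeting $K$, such that:
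\begin{itemize}
\item[(i)] the leaf volume of $G_K\cap B^u(y,1)$ is bounded away from zero for $y\in O_K$;
\item[(ii)] Lebesgue almost every point of $G_K$ belongs to $B(\mu_K)$.
\end{itemize}
There are three cases, according to the smallest center exponent of the Gibbs $u$-states supported in $K$. This minimum is attained by an ergodic state.

\smallskip
\emph{The smallest exponent is negative.} We argue as in \cite{BV}. Let $\mu_K$ be an ergodic state with negative exponent, and let $G_K=B(\mu_K)$. Some strong unstable disk in $K$ has a positive volume subset of points of $G_K$ with Pesin stable manifolds of uniform size, tangent to $E^{cs}$. Absolute continuity of the Pesin stable lamination gives (i) near this disk. Typical leaves of any other ergodic Gibbs $u$-state in $K$ meet $O_K$, so its basin intersects $B(\mu_K)$. Hence there is no other such state, and alternative (a) holds.

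\smallskip
\emph{The smallest exponent is zero.} Let $\mu_K$ be an ergodic state with zero exponent. Alternative (a) holds by Theorem~\ref{t.D}. Let $G_K$ be the set of points $z$ such that $\omega(z)$ meets no other minimal set. By Proposition~\ref{p.cross} its interior meets $K$, which gives (i). For almost every $z\in G_K$, any accumulation point of the empirical measures is a Gibbs $u$-state supported in $\omega(z)$. The support of each of its ergodic components contains a minimal set, which can only be $K$. By Theorem~\ref{t.D} these components all equal $\mu_K$. This proves (ii).

\smallskip
\emph{The smallest exponent is positive.} Alternative (b) holds by Proposition~\ref{p.disk}. Let $G_K=\{z:\omega(z)\subset K\}$. It contains the strong stable leaves through a center unstable disk in $K$, which gives (i). By Proposition~\ref{p.gibbs}, $\liminf\psi_n/n\ge c$ almost everywhere on $G_K$. By domination, some iterate $g=f^q$ then satisfies
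$$
\limsup_{n\to\infty}\frac1n\sum_{j=1}^n\log\|Dg^{-1}\mid E^{cu}_{g^j(z)}\|<0
\quad\text{for almost every } z\in G_K.
$$
By \cite[Theorem~A]{ABV}, almost every such point is in the basin of an ergodic measure with positive exponents along $E^{cu}$ and absolutely continuous conditional measures on the corresponding unstable manifolds. Averaging, we get measures of this kind for $f$, supported in $K$. The basin of each of them has full volume in a center unstable disk inside $K$. Since $\cW^s$ is absolutely continuous, it has full volume in an open set that meets $K$. By minimality, some iterate of one such open set intersects any other. So there is only one such measure, $\mu_K$, and (ii) holds. Being physical, $\mu_K$ is a Gibbs $u$-state.

\smallskip
To conclude, let $G=\bigcup_KG_K$. For any plaque $P$, consider the limits of sequences $y_i\in f^{n_i}P$ whose leaf distance to $f^{n_i}\partial P$ tends to infinity. They form a non-empty, compact, invariant, $\cW^u$-saturated set, which contains a minimal set. So some iterate of $P$ contains a ball $B^u(y,2)$ with $y$ in some $O_K$. By (i) and the compactness of $\cX$, there is $c>0$ such that $m_P(G)\ge c$ for every plaque $P$.

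Since $G$ is invariant, its conditional $m_P$-probability given the first $n$ letters is also at least $c$, for every $n$. By the martingale convergence theorem, $m_P(G)=1$. As $\cW^u$ is absolutely continuous, $G$ has full volume in $N$, and each $G_K$ has positive volume. By (ii), each $\mu_K$ is physical and the union of their basins has full volume. In particular there are no other physical measures. Finally, $\supp\mu_K=K$ by minimality. This completes the proof of Theorem~\ref{t.C}.\qed

\end{document}
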